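# The size of $k$-systems of curves on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $k$-system is a set of non-isotopic essential simple closed curves that pairwise cross at most $k$ times. We show that on a surface of complexity $\xi=3g-3+n$, the largest $k$-system has between $(c(1+k/\xi))^\xi$ and $(C(1+k/\xi))^\xi$ curves, where $c,C$ are absolute constants. In particular it grows like $k^\xi$ on a fixed surface. The upper bound comes from a sharp crossing lemma for simple curves, proved with the uniformization method of Aougab and Souto. We also prove Greene's conjecture that, for fixed $k$, the largest $k$-system in genus $g$ has order $g^{k+1}$.

## 1. Introduction

Let $S$ be an oriented surface of genus $g$ with $n$ punctures, and let $\bar S$ be the surface with the punctures filled in. Write $\chi=\chi(S)$ and assume $\xi=3g-3+n\ge1$. Then $g$, $n$ and $|\chi|$ are at most $4\xi$.

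A *curve* is an isotopy class of non-trivial, non-peripheral simple closed curves. Let $N_k(S)$ be the largest size of a set of curves with pairwise intersection numbers at most $k$. For a finite set $\Gamma$ of curves, $\operatorname{cr}(\Gamma)$ is the sum of $i(\gamma,\gamma')$ over unordered pairs. Throughout, $c$ and $C$ denote positive **absolute** constants, which may change from line to line.

Juvan, Malnič and Mohar [JMM] proved in 1996 that $N_k(S)$ is finite. The problem of finding its order of growth, popularized by Farb and Leininger, has two regimes.

**Fixed surface, large $k$.** The torus is solved: the answer is $k+O(1)$ and is known exactly (see [BFKKS] and its references). This also covers $\xi=1$. For $\xi\ge2$ the order of growth was unknown. Counting simple geodesics [Mi] gives a lower bound of order $k^\xi$, with a constant depending on $S$. The best upper bound we know of is due to Hubard and Parlier [HP]:
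$$N_k(S)\le e^6(|\chi|+1)\,e^{6\sqrt{2k|\chi|}}.$$
They deduce it from a crossing inequality for $m\ge e^6(|\chi|+1)$ closed curves, not necessarily simple:
$$\operatorname{cr}(\Gamma)>\frac{m^2}{128|\chi|}\log^2\frac{m}{e^6(|\chi|+1)}.$$
Baader, Jörg and Parlier [BJP] showed that this has the right order for simple curves when $m$ is polynomial in $g$.

**Fixed $k$, large surface.** Przytycki [Pr] proved the bound $O_k(|\chi|^{k^2+k+1})$, which Aougab, Biringer and Gaster [ABG] improved. For closed surfaces, Greene [Gr] proved the bound $O_k(g^{k+1}\log g)$, gave examples of order $g^{k+1}$, and conjectured that the latter is the truth. Aougab and Gaster [AG] proved the case $k=1$. They state that they expect their method to extend to all $k$.

We determine the order of growth in both regimes.

**Theorem 1.** *For all $S$ and all $k\ge0$,*
$$\bigl(c(1+k/\xi)\bigr)^{\xi}\le N_k(S)\le\bigl(C(1+k/\xi)\bigr)^{\xi}.$$
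*In particular, $N_k(S)=\Theta_S(k^{3g-3+n})$ as $k\to\infty$.*

**Theorem 2.** *Every set $\Gamma$ of $m$ curves on $S$ satisfies*
$$\operatorname{cr}(\Gamma)\ge \xi m^2\,(c\,m^{1/\xi}-1).$$
*For every $m$ there is such a set with $\operatorname{cr}(\Gamma)\le C\xi m^{2+1/\xi}$. So for $m\ge C^\xi$, the minimum is $\xi m^{2+1/\xi}$ up to absolute constants.*

**Theorem 3.** *For all $S$ and all $k\ge1$, we have $N_k(S)\le (Ck|\chi|)^{k+1}$. Together with Greene's examples, this gives $N_k(S)=\Theta_k(g^{k+1})$ for closed surfaces.*

**Method.** Aougab and Souto [AS] bounded the number of types of a curve with $K$ self-intersections. Their idea is to uniformize the surface using the crossings of the curve, and then apply Cauchy–Schwarz against the area. This gives a hyperbolic metric in which the curve has length $O(\sqrt{|\chi|K})$, and it remains to count short curves. Hubard and Parlier applied this idea to families of curves.

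For simple curves there is an obstacle. The resulting surface may have thin collars, where twisting is cheap. It can then carry exponentially many (in $L$) simple geodesics of length at most $L$. We therefore keep only the conformal structure, and run the Aougab–Souto argument in a metric that inflates each collar. Crossing a collar then costs about $1/\lambda$, twisting in it costs about $\lambda$, and these factors cancel in a lattice point count (§§2–4). The lower bounds are proved in §5. Theorem 3 has a separate, combinatorial proof in §6.

## 2. Uniformizing a family of curves

The following lemma is the argument of [AS, Theorem 1.2], with a square in place of a circle at each crossing. As in the classical length–area method, this allows arbitrary conformal weights.

**Lemma 2.1.** *Let $\Gamma$ be a finite set of curves, and let $K=\operatorname{cr}(\Gamma)$. There is a complete finite-area hyperbolic structure $X$ on $S$ with the following property. For every bounded Borel function $\rho\ge0$, the curves have smooth simple representatives with*
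$$\sum_{\gamma\in\Gamma}\int_\gamma\rho\,ds\le2\Bigl((K+1)\int_X\rho^2\,dA\Bigr)^{1/2}.$$

*Proof.* Draw $\Gamma$ in minimal position without triple points. Give a regular neighbourhood of the union a flat metric, built from:

- a unit square at each crossing;
- a very short rectangle of width 1 along each arc between crossings;
- a cylinder of width 1 and very small circumference around each curve without crossings.

Each $\gamma$ is then the core of a flat cylinder $U_\gamma$ of width 1. Every point lies in at most two of these cylinders, and we may assume that their areas sum to at most $2K+2$.

Extend the flat metric to a Riemannian metric on $\bar S$, and let $X$ be the complete hyperbolic metric on $S$ in its conformal class. On the cylinders, write $ds=\varphi\,ds_0$, where $ds_0$ is flat.

The average $\rho$-length of the core circles of $U_\gamma$ is $\int_{U_\gamma}\rho\varphi\,dA_0$. Represent $\gamma$ by a circle of at most average length. By Cauchy–Schwarz,
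$$\sum_\gamma\int_{U_\gamma}\rho\varphi\,dA_0\le(2K+2)^{1/2}\Bigl(2\int_X\rho^2dA\Bigr)^{1/2}.\qquad\blacksquare$$

## 3. From the metric to a priced graph

A *priced graph* is a finite graph $T\subset\bar S$ whose faces are open discs and whose vertices include the punctures, together with the following data.

- There are disjoint closed annuli $A_j\subset S$, called *necks*, whose cores are distinct curves.
- The set $T\cap A_j$ consists of the two boundary circles, each a single loop edge called a *rim*, and one edge $s_j$ joining them, called the *seam*.
- Exactly one further edge ends at the vertex of each rim.
- Each neck has a parameter $\lambda_j\in(0,1]$. Its rims have price $1/\lambda_j$ and its seam has price $\lambda_j$. All other edges have price 1.

The *cost* $\|\gamma\|$ of a curve is the least total price of the crossings with $T$ of a simple transverse representative.

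**Proposition 3.1.** *If $\operatorname{cr}(\Gamma)=K$, there is a priced graph with at most $C\xi$ edges such that*
$$\sum_{\gamma\in\Gamma}\|\gamma\|\le C\sqrt{\xi(K+1)}.$$

*Proof.* Take $X$ from Lemma 2.1. We use the collar theorem [Bu, Chapter 4] in the following form. The primitive closed geodesics of length $\ell<1/10$ are simple and disjoint, and there are at most $\xi$ of them. Each has a collar with metric
$$dr^2+h^2d\theta^2,\qquad \theta\in\mathbb R/\mathbb Z,\quad h=\ell\cosh r.$$
Each cusp has the same form with $h=e^r$. The regions $\{h<2\}$ are embedded and disjoint. On the complement $X_0$ of the regions $\{h<1\}$, the injectivity radius is at least $10\varepsilon$, for an absolute constant $\varepsilon\in(0,1/100)$.

*The weight.* In each collar put $\lambda=\sqrt\ell$, and put $\rho=1+\lambda/h$ on $\{h<1\}$. Put $\rho=1$ everywhere else. In one collar,
$$\int(\lambda/h)^2\,dA\le\int_{\mathbb R}\frac{dr}{\cosh r}=\pi .$$
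Hence $\int_X\rho^2dA\le C\xi$. Fix representatives of total $\rho$-length $\Lambda\le C\sqrt{\xi(K+1)}$.

*The graph.* Each parameter below is chosen using the coarea formula. We take it generic, and such that the relevant crossing count is at most twice its average.

1. Take a maximal $\varepsilon$-separated set in $X_0$. By area it has at most $C\xi$ points, and each ball of radius $4\varepsilon$ contains at most $C$ of them. Around each point draw a circle with radius in $(\varepsilon,2\varepsilon)$. These *small circles* bound open discs covering $X_0$. They cross each other at most $C\xi$ times. Choose the radii so that they cross $\Gamma$ at most $C\Lambda$ times in total.

2. In each cusp, and on each side of each collar, draw a loop $\{h=t\}$ with $t\in(1/4,1/2)$. These loops miss the small circles. Since $|\nabla h|\le h$, we can choose them to cross $\Gamma$ at most $C\Lambda$ times in total. They bound the necks, with parameters $\lambda$, and one punctured disc in each cusp.

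3. Through each collar draw a segment $\{\theta=\theta_0\}$, extended in both directions until it first meets a small circle. In each cusp do the same, starting at the puncture. Count its crossings with $\Gamma$ with weight $\lambda$ in a neck, 0 in a punctured disc, and 1 elsewhere. Since $|\nabla\theta|=1/h$, the weight times $|\nabla\theta|$ is at most $4\rho$. So we can make the total weighted count at most $C\Lambda$.

Let $T$ be the union of these circles, loops and segments. It has at most $C\xi$ edges.

No small disc contains another, so overlapping discs have crossing boundaries. Hence the circles of the discs covering one component of $X_0$ form a connected set. The segments join these sets to each other and to the loops. Thus $T$ is connected.

The necks and punctured discs are cut into discs by the segments. Any other face either lies in a small disc, or avoids all small discs and lies in an annulus $\{t<h<1\}$. In the second case it misses an arc crossing that annulus, namely the segment continued towards the centre of the small circle it meets. In both cases the face lies in an open disc that does not contain all of $T$. Since $T$ is connected, the face is a disc. So $T$ is a priced graph.

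*The cost.* Consider an arc of $\gamma$ in a neck or punctured disc with both ends on the same loop. Since $\gamma$ is simple, this arc cuts off an unpunctured disc. Isotope all such arcs so that they run just outside the loop. Each then crosses $T$ at most once, at price 1. By step 2, this adds at most $C\Lambda$ to the total price.

Every remaining arc in a neck traverses it, and pays $2/\lambda$ at the rims. Its $\rho$-length is at least
$$\int_{-1}^1\frac{\lambda\,dr}{\ell\cosh r}\ge\frac1\lambda.$$
So the rims contribute at most $2\Lambda$. All other crossings were bounded in steps 1 and 3. $\blacksquare$

## 4. Counting cheap curves

**Lemma 4.1.** *Let $d\le2\xi$ and $a_1,\dots,a_d>0$. Consider the vectors $z\in\mathbb Z_{\ge0}^d$ such that $\sum a_iz_i\le M$, and $z_i\ge1$ whenever $a_i>1$. Their number is at most $(C(1+M/\xi))^{2\xi}/\prod a_i$.*

*Proof.* Attach to $z$ the unit cube whose $i$th side is $[z_i-1,z_i]$ if $a_i>1$, and $[z_i,z_i+1]$ otherwise. These cubes have disjoint interiors and lie in the simplex $\{x\ge0,\ \sum a_ix_i\le M+2\xi\}$. Its volume is
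$$\frac{(M+2\xi)^d}{d!\prod a_i}\le\frac{(M+2\xi)^{2\xi}}{(2\xi)!\prod a_i}.$$
Now use $(2\xi)!\ge(2\xi/e)^{2\xi}$. $\blacksquare$

**Proposition 4.2.** *For a priced graph as in Proposition 3.1, at most $(C(1+L/\xi))^{2\xi}$ curves have cost at most $L$.*

We first set up coordinates. Discard the neck cores, of which there are at most $\xi$.

View each face as a polygon. A simple representative is *normal* if none of its arcs in a face has both ends on the same side. Cheapest representatives are normal, since an innermost such arc could be pushed across the edge.

A *band* is a pair of sides of a face. Its *weight* is the number of arcs joining those sides. The weight vector $x$ determines the curve, and the total price is linear in $x$. For each curve choose a cheapest normal representative, breaking ties by the lexicographic order on $x$.

The *pattern* of the curve is the set of bands of positive weight. In a face with $s$ sides it is a non-crossing graph on $s$ points. Such a graph is a subgraph of a triangulated polygon, so there are at most $16^s$ choices. Hence there are at most $C^\xi$ patterns.

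Fix the pattern $\tau$ of a chosen representative $\gamma$. Regard $\tau$ as a connected graph whose edges are its bands. Its vertices, called *switches*, are the edges of $T$ crossed by $\gamma$. Let $V$ be the space of real weightings of $\tau$ whose sums on the two sides of each switch $e$ agree. Denote the common sum by $y_e$.

Let $I$ be the set of necks whose seam is crossed. Since $\gamma$ is not a core, for each $j\in I$ we can choose a crossed rim $\beta_j$ of $A_j$. Put
$$V_0=\{x\in V: y_{\beta_j}=0\text{ for all }j\in I\}.$$

**Lemma 4.3.** $\dim V_0\le2\xi-|I|$.

*Proof.* This is a relative version of Thurston's dimension count for train tracks (see [PH]).

*Step 1: complementary regions.* On each switch take the smallest interval containing its points of $\gamma$. Let $N$ be a thin neighbourhood of the union of $\gamma$, these intervals, and the rectangles between consecutive arcs of each band. Then $N$ is homotopy equivalent to $\tau$. Call the components of $S\setminus N$ *regions*.

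The boundary of a region alternates between subarcs of $\gamma$ and *gaps*. A gap is an interval of a switch between adjacent bands on the same side. A switch of valence $d$ has $d-2$ gaps.

A boundary circle without gaps is parallel to all of $\gamma$. So a region without gaps is not a disc or a once-punctured disc. It is not an annulus either, since $S$ is not a closed torus.

No region is a disc with one gap. Otherwise, replacing its subarc of $\gamma$ by the gap would lower the price.

No region $R$ is a disc with two gaps. Suppose otherwise, and let $a,a'$ be its two subarcs of $\gamma$, with band vectors $[a],[a']$. Replace either subarc by a parallel copy of the other, drawn inside $R$. This gives simple normal representatives of $\gamma$ with weights $x\pm([a]-[a'])$. Our choice of $x$ forces $[a]=[a']$. Thus every band adjacent to $R$ has $R$ on both of its sides. Going around the switches and using connectedness, we see that $R$ is the only region. The total number of gaps is $-2\chi(\tau)$, so $\chi(\tau)=-1$. Then $\chi(S)=\chi(\tau)+1=0$, a contradiction.

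*Step 2: cutting along the rims.* For $j\in I$, the part of $\beta_j$ outside $N$ is a single arc $b_j$, which contains the vertex of the rim. Cut the regions along these arcs to obtain *pieces*. Call the gaps, and the two copies of each $b_j$, *marks*.

No piece is a disc with one mark. By Step 1, that mark would be a copy of some $b_j$. We could then push the remaining side of the disc across $b_j$. This removes two crossings of price at least 1 and creates one crossing of price at most 1, contradicting minimality.

Let $R$ be a region or piece with $\mu$ marks, genus $h$, $p$ punctures and $d$ boundary circles. Put
$$\sigma(R)=\mu-3\chi(R)-p=\mu+6h+3d+2p-6 .$$
Every region has $\sigma\ge0$. Every piece has $\sigma\ge0$, except for discs with two marks. We call these *bigons*; they have $\sigma=-1$. The only pieces with $\sigma=0$ are discs with three marks and once-punctured discs with one mark.

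Each cut lowers the sum of $\sigma$ by 1. So a region cut along $t$ arcs gives at most $t+1$ pieces, with total $\sigma$ at least $-t$. At most $t$ of them are bigons. Therefore there are at most $|I|$ bigons in all.

Suppose $\tau$ has $b$ bands and $v$ switches. Then
$$\sum_{\rm regions}\sigma=2(b-v)-3\bigl(\chi(S)+b-v\bigr)-n=2\xi-(b-v).$$
Let $\sigma^+$ be the sum of $\sigma$ over the pieces that are not bigons. The bound on bigons gives
$$\sigma^+\le2\xi-(b-v).\tag{1}$$

*Step 3: the rank of the equations.* Split each switch $\beta_j$ into two vertices, one for each side, and call the resulting graph $\tau'$. The space $V_0$ is defined by one equation for each of the $v+|I|$ vertices of $\tau'$. Each end of a band occurs in one equation, with coefficient $\pm1$.

It follows that on each component of $\tau'$ the equations satisfy at most one linear relation, up to scale. Call the component *balanced* if they satisfy one. If $B$ components are balanced, then
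$$\dim V_0=b-v-|I|+B.$$
By (1), it suffices to prove $B\le\sigma^+$.

On a balanced component, the signs in the relation orient the bands. At an unsplit switch the bands enter on one side and leave on the other. At each half of a split switch they all enter or all leave. Along the boundary of a piece, the orientation therefore reverses exactly at the marks. So every boundary circle running along a balanced component has an even number of marks.

We check $B\le\sigma^+$ separately in each component $\Sigma$ of $S$ cut along the $\beta_j$. Since the $\beta_j$ are distinct curves, $\chi(\Sigma)<0$. Suppose $\Sigma$ contains $u\geq1$ components of $\tau'$.

Suppose $u=1$ and this component is balanced. Euler's formula gives
$$\chi(\Sigma)=\sum_{R\subset\Sigma}\bigl(\chi(R)-\mu(R)/2\bigr),$$
so some piece is not a bigon. That piece has an even number of marks, so it has $\sigma\ge1$.

Suppose $u\ge2$. Then $I\neq\emptyset$, so every boundary circle of a piece has a mark. A piece with $d\ge2$ therefore has $\sigma\ge4d-6\ge2(d-1)$. Since $\Sigma$ is connected, $\sum_R(d(R)-1)\ge u-1$. So $\Sigma$ contributes at least $2(u-1)\ge u$ to $\sigma^+$. $\blacksquare$

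*Proof of Proposition 4.2.* Fix a pattern. Consider the following linear functions on $V$, each with an assigned coefficient:

- $y_{\beta_j}$ for $j\in I$, with coefficient $1/\lambda_j$;
- $y_{s_j}$ for $j\in I$, with coefficient $\lambda_j$;
- the weight of each band having an end on an edge that is not a seam, with coefficient 1.

These functions separate the points of $V$. Indeed, any omitted band joins the two sides of a seam $s_j$, and its weight is determined by $y_{s_j}$ and the other weights.

Select all the $y_{\beta_j}$, together with $\dim V_0$ further functions from the list that separate the points of $V_0$. By Lemma 4.3 we have selected at most $2\xi$ functions. Their values $z_i$ determine a curve with this pattern.

Their coefficients $a_i$ satisfy $\prod a_i\ge1$, because a factor $\lambda_j$ can occur only together with $1/\lambda_j$. A curve with this pattern and cost at most $L$ has $\sum a_iz_i\le3L$ and $y_{\beta_j}\ge1$. Apply Lemma 4.1 and sum over the $C^\xi$ patterns. $\blacksquare$

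**Proof of the first assertion of Theorem 2 and the upper bound in Theorem 1.** Let $|\Gamma|=m$ and $\operatorname{cr}(\Gamma)=K$. By Proposition 3.1, at least $m/2$ of the curves have cost at most $C\sqrt{\xi(K+1)}/m$. Proposition 4.2 then gives
$$m^{1/\xi}\le C\Bigl(1+\frac K{\xi m^2}\Bigr).$$
This is the inequality in Theorem 2. For a $k$-system, $K\le km^2/2$, which gives the upper bound in Theorem 1. $\blacksquare$

## 5. Large $k$-systems

**Proposition 5.1.** *For every integer $q\ge1$, there are at least $c^\xi q^{2\xi}$ curves that pairwise cross at most $C\xi q^2$ times.*

The difficulty is to obtain connected curves with constants uniform in $S$. We use a discrete analogue of Mirzakhani's unfolding argument [Mi]: we fix the curve and vary the coordinate system.

On the once-punctured torus, take the primitive vectors in $[1,q]^2$. From now on exclude this surface. A *type* is a class under orientation-preserving homeomorphisms of $S$, which may permute the punctures. Put $G=(g+1)^{2g}$.

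**Counting graphs.** Consider connected graphs in $S$ with at most $E$ edges, whose faces are discs or once-punctured discs. There are at most $C^EG$ types of these, even with a subgraph marked.

To see this, take a spanning tree, and a spanning tree of the dual graph avoiding it. Exactly $2g$ edges remain. The graph is determined by:

- a plane tree;
- the positions and the pairing of $4g$ half-edges on that tree;
- non-crossing chords in the single resulting face;
- the set of punctured faces and the marked subgraph.

The pairing has at most $(4g)^{2g}$ choices. Everything else has at most $C^E$ choices.

**Frames.** Let $\alpha=\alpha_1\cup\dots\cup\alpha_r$ be a union of $r\ge1$ disjoint distinct curves. A *frame* for $\alpha$ is a maximal system of disjoint, non-parallel essential arcs in $S$ cut along $\alpha$, with ends on the boundary. Its faces are hexagons and once-punctured discs bordered by one arc. By Euler's formula it has $2\xi$ arcs.

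A weighting of the arcs gives a total weight at each of the $2r$ boundary circles. These $2r$ totals are linearly independent functions. Indeed, in each component the graph formed by boundary circles and arcs is connected, and it is not bipartite, since a face has one or three arcs.

We use Dehn–Thurston coordinates (see [PH]) in the following form. Consider multicurves all of whose components cross $\alpha$, and whose arcs are parallel to arcs of the frame. They correspond bijectively to the following data:

- non-negative integer weights on the arcs, with the same total $\ell_i$ on both sides of each $\alpha_i$;
- a twist $t_i\in\mathbb Z$ for each $i$ with $\ell_i>0$.

The intersection number with $\alpha_i$ is $\ell_i$. A Dehn twist about $\alpha_i$ changes $t_i$ by $\ell_i$.

*Proof of Proposition 5.1.* Put $L=8\xi q$. A *pair* $(\gamma,\mu)$ consists of a curve $\gamma$ and a non-empty multicurve $\mu$, such that every component of $\mu$ crosses $\gamma$ and $i(\gamma,\mu)\le L$. The pair is *reduced* if $\mu$ has no parallel components. Let $P$ be the number of types of pairs, and $P_0$ the number of types of reduced pairs.

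*Step 1: $P\ge c^\xi Gq^{2\xi}$.* Let $\gamma$ cut off a one-holed torus if $g\ge1$, and a twice-punctured disc if $g=0$.

There are at least $c^\xi G$ types of frames for $\gamma$. This is trivial for $g\le2$. For $g\ge3$, put $h=g-1$. The number of rooted one-vertex, one-face maps of genus $h$ is $(4h)!/(4^h(2h+1)!)$ [HZ], and each map has at most $4h$ rootings. Each map, with its vertex blown up to $\gamma$, extends to a frame. A frame contains at most $2^{2\xi}$ such maps. The claim follows.

In a given frame choose arcs $a,a'$ on opposite sides of $\gamma$. Give $a$ a weight in $(2\xi q,2\xi q+q]$, and give the arcs other than $a,a'$ weights in $[1,q]$. The matching condition then determines a positive weight for $a'$. Choose a twist in $[1,q]$.

This produces $q^{2\xi}$ multicurves $\mu$ with $q<i(\gamma,\mu)\le L$. They lie in distinct orbits of the Dehn twist about $\gamma$.

Since all weights are positive, $(\gamma,\mu)$ determines the frame. Modulo that Dehn twist, a symmetry of the frame is determined by the images of one arc end on each side of $\gamma$. So each type of pair arises at most $2(4\xi)^2$ times. This proves Step 1.

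*Step 2: $P_0\ge c^\xi Gq^{2\xi}$.* By the graph count, there are at most $C^\xi G$ types of multicurves $\alpha$ with a frame. Fix a model of each type, with numbered components. Represent each reduced type once as $(\gamma,\alpha)$ in one of these models, with twists $1\le t_i\le\ell_i$.

For $w\in\mathbb Z_{\ge1}^r$, let $P_w$ count those representatives that have $r$ components and satisfy $\sum w_i\ell_i\le L$. Then
$$P\le\sum_{r\le\xi}\sum_wP_w,\qquad P_w\le P_0.$$

In a given model, $\gamma$ is determined by the $\ell_i$, the $t_i$, and a fixed set of $2\xi-2r$ arc weights. This follows from the independence of the boundary totals. Apply Lemma 4.1 with $M=3L$, giving $\ell_i$ and $t_i$ the coefficient $w_i$ and the arc weights the coefficient 1. We get
$$P_w\le Q\prod_iw_i^{-2},\qquad Q=C^\xi Gq^{2\xi}.$$
Hence $P_w\le P_0^{1/4}Q^{3/4}\prod w_i^{-3/2}$. Summing over $r$ and $w$ gives $P\le C^\xi P_0^{1/4}Q^{3/4}$. Step 2 now follows from Step 1.

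*Step 3: a common coordinate system.* For each reduced representative $(\gamma,\alpha)$, the arcs of $\gamma$ form bundles parallel to the arcs of the frame. Add to $\alpha$ parallel arcs disjoint from $\gamma$: one on each side of each bundle, and one after every $q$ strands within it. For an empty bundle, add the frame arc itself.

The resulting connected graph $H\supset\alpha$ has at most $C(\xi+L/q)\le C\xi$ edges. Its faces are discs or once-punctured discs. The curve $\gamma$ meets only unpunctured faces, and meets each in at most $q$ arcs.

There are at most $C^\xi G$ types of $(H,\alpha)$. By Step 2, after applying homeomorphisms, at least $c^\xi q^{2\xi}$ reduced types share the same $(H,\alpha)$. Their curves $\gamma$ are distinct, because the pairs have distinct types. Straighten their arcs to chords in each face. Any two of the curves then cross at most $q^2$ times in each of at most $C\xi$ faces. $\blacksquare$

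**End of the proofs of Theorems 1 and 2.** Let $C_1$ be the constant in the crossing bound of Proposition 5.1. If $k\ge C_1\xi$, take $q=\lfloor\sqrt{k/(C_1\xi)}\rfloor$ to obtain the lower bound in Theorem 1. For smaller $k$, the bound follows from $N_k(S)\ge1$ after decreasing $c$.

By that lower bound, for every $m$ there are $m$ curves that pairwise cross at most $C\xi m^{1/\xi}$ times. This gives the second assertion of Theorem 2. $\blacksquare$

## 6. Proof of Theorem 3

We adapt Przytycki's induction for arcs [Pr] to closed curves, using special factors from combinatorics on words [Ca].

Let $\Gamma$ be a $k$-system. If $S$ is closed, puncture it away from representatives in minimal position; $\Gamma$ remains a $k$-system. Choose a trivalent spine. It has $D\le6(|\chi|+1)$ directed edges.

Orient each curve, and write it as a bi-infinite periodic edge path without backtracking. A *strand* is a position in this path, modulo its period. Simple curves are primitive, so distinct strands have distinct forward paths. A *word* is a non-empty finite path that occurs in some curve of $\Gamma$.

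For a path $u$, let $\mathsf Lu$ and $\mathsf Ru$ be its one-edge backward extensions, entering from the left and from the right. Let $u\mathsf L$ and $u\mathsf R$ be its forward extensions, turning left and right.

For paths $x,y$ with the same last edge, write $x<y$ if $x$ ends with $\mathsf Lu$ and $y$ ends with $\mathsf Ru$, for some non-empty $u$. Such paths are comparable unless one is a suffix of the other.

Suppose that $x<y$, that $x\mathsf R$ occurs in one curve, and that $y\mathsf L$ occurs in a second, possibly equal, curve. The two strands at the last edges of $x$ and $y$ are then called an *inversion*.

An inversion determines a pair of lifts to the universal cover with linked endpoints. It can be recovered from the last common edge of these lifts. Orbits of linked pairs of lifts correspond to intersection points (compare [CL]). Hence:

> **(I)** No curve has an inversion with itself. Two curves of $\Gamma$ have at most $k$ inversions.

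A word $u$ is *left special* if $\mathsf Lu$ and $\mathsf Ru$ are both words. Every non-empty prefix of a left special word is left special. A sufficiently long word determines its first strand, so there are finitely many left special words. They therefore form at most $D$ finite binary trees, one for each first edge. Let $W$ be the set of all leaves of these trees.

**Lemma 6.1.** $|\Gamma|\le D+|W|$.

*Proof.* Let $\sim_j$ be the equivalence relation on $\Gamma$ generated by sharing a word of length $j$. It has at most $D$ classes when $j=1$, and $|\Gamma|$ classes when $j$ is large.

Let $u$ be a word of length $j$. A curve containing $u$ contains $\mathsf Lu$ or $\mathsf Ru$. So the curves containing $u$ lie in at most two classes of $\sim_{j+1}$.

Suppose they lie in two classes. Then $u$ is left special. Neither $u\mathsf L$ nor $u\mathsf R$ is left special, since such a word would join the two classes. Thus $u\in W$.

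So, on passing from $\sim_{j+1}$ to $\sim_j$, the number of classes drops by at most the number of elements of $W$ of length $j$. Sum over $j$. $\blacksquare$

A *fork* is a word $u$ such that $u\mathsf L$ and $u\mathsf R$ are both left special. Equivalently, all four two-sided extensions of $u$ are words. The *colour* of a fork is its last edge.

**Lemma 6.2.** *Let $u$ be a fork. In any occurrence of $\mathsf Lu\mathsf L$ or $\mathsf Ru\mathsf R$ in a curve, the edges of $u$ occupy distinct strands.*

*Proof.* Suppose $\mathsf Lu\mathsf L$ occurs in a curve of period $p<|u|$. The prefix $u'$ of $u$ of length $|u|-p$ is also a suffix of $u$. By periodicity, $u$ begins with $u'\mathsf L$ and ends with $\mathsf Lu'$. So the word $\mathsf Ru\mathsf R$ contains both $\mathsf Ru'\mathsf L$ and $\mathsf Lu'\mathsf R$. This contradicts (I). The other case is symmetric. $\blacksquare$

**Lemma 6.3.** *Let $u_1,\dots,u_r$ be forks of one colour, each a proper prefix of the next. Then $r\le2k+1$.*

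*Proof.* Read each $u_j$ backwards from its last edge. Record $-1$ for each left predecessor and $+1$ for each right predecessor, and finish with $0$. Order these sequences lexicographically. If the sequence of $u_i$ is at most that of $u_j$, then $\mathsf Lu_i<\mathsf Ru_j$.

Let $J$ be the set of $j<r$ for which $u_r$ begins with $u_j\mathsf L$. If $J$ is non-empty, choose $i\in J$ with the least sequence. Take a curve containing $\mathsf Lu_i\mathsf R$ and a curve containing $\mathsf Ru_r\mathsf R$.

The second curve contains $\mathsf Ru_j\mathsf L$ for every $j\in J$. So each $j\in J$ gives an inversion. These inversions are distinct by Lemma 6.2, so $|J|\le k$. Symmetrically, $u_r$ begins with $u_j\mathsf R$ for at most $k$ indices $j$. $\blacksquare$

*Proof of Theorem 3.* Fix one of the trees, and let $\mathcal A_{k+1}$ be its set of leaves. An *antichain* is a set of its words, none of which is a prefix of another. The *meets* of an antichain are the longest common prefixes of its pairs of distinct elements. A non-empty antichain $\mathcal A$ has exactly $|\mathcal A|-1$ meets, and all of them are forks.

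We construct antichains $\mathcal A_k,\dots,\mathcal A_1$ with these properties:

- $\mathcal A_j$ consists of meets of $\mathcal A_{j+1}$ of a single colour $e_j$;
- $|\mathcal A_j|\ge(|\mathcal A_{j+1}|-1)/(DM_j)$, where $M_k=3^{2k+1}$ and $M_j=2k+1$ for $j<k$;
- no meet of $\mathcal A_k$ has colour $e_k$.

Given $\mathcal A_{j+1}$, let $\mathcal B$ be the set of its meets of the most frequent colour. For $j<k$, Lemma 6.3 partitions $\mathcal B$ into at most $2k+1$ antichains. Take the largest.

For $j=k$, label each element of $\mathcal B$ independently and uniformly by $\mathsf L$, $\mathsf R$ or "stop". Keep $u\in\mathcal B$ if it is labelled "stop" and, at each of its proper prefixes in $\mathcal B$, it turns in the direction given by the label. By Lemma 6.3, each element is kept with probability at least $3^{-(2k+1)}$. The kept elements form an antichain with no meet in $\mathcal B$. Choose an outcome of at least average size.

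Every meet of $\mathcal A_j$ is also a meet of $\mathcal A_{j+1}$. This gives the third property. It also shows that no element of $\mathcal A_j$ with $j<k$, and no meet of $\mathcal A_1$, has colour $e_k$.

**Claim.** $|\mathcal A_1|\le1$.

Suppose that $u_1,v_1\in\mathcal A_1$ are distinct, with meet $z$. Say $u_1$ begins with $z\mathsf L$ and $v_1$ begins with $z\mathsf R$.

Let $u,v$ be any left special words with the same last edge, beginning with $z\mathsf L$ and $z\mathsf R$ respectively. Then $\mathsf Ru$ and $\mathsf Lv$ are comparable. Otherwise one is a suffix of the other, and the longer word contains both $\mathsf Rz\mathsf L$ and $\mathsf Lz\mathsf R$, contradicting (I).

Put $u_0=v_0=z$ and $(\phi_0,\psi_0)=(\mathsf L,\mathsf R)$. For $j\ge1$, given $u_j,v_j\in\mathcal A_j$, put
$$(\phi_j,\psi_j)=\begin{cases}(\mathsf R,\mathsf L)&\text{if }\mathsf Ru_j<\mathsf Lv_j,\\(\mathsf L,\mathsf R)&\text{if }\mathsf Lv_j<\mathsf Ru_j.\end{cases}$$
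If $j<k$, choose $u_{j+1},v_{j+1}\in\mathcal A_{j+1}$ beginning with $u_j\phi_j$ and $v_j\psi_j$ respectively. This is possible because $u_j$ and $v_j$ are meets of $\mathcal A_{j+1}$.

Since $u_k$ and $v_k$ are forks, there are curves $\gamma$ containing $\mathsf Ru_k\phi_k$ and $\gamma'$ containing $\mathsf Lv_k\psi_k$. For each $j=0,\dots,k$, the strands at the ends of $u_j$ and $v_j$ form an inversion. By (I), two of these inversions coincide, say for indices $i<j$. They have the same colour, so $j<k$.

The words $v_i$ and $v_j$ end at the same strand of $\gamma'$. Therefore $\mathsf Lv_i$ is a suffix of $\mathsf Lv_j$, and $\psi_i=\psi_j$. So $\mathsf Ru_i$ compares with $\mathsf Lv_j$ exactly as it does with $\mathsf Lv_i$. Thus the pair $(u_i,v_j)$ also satisfies the condition for an inversion.

Now take curves $\delta$ containing $\mathsf Ru_k\mathsf R$ and $\delta'$ containing $\mathsf Lv_k\mathsf L$. Consider the $k+1$ pairs
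$$(u_0,v_0),\ \dots,\ (u_{k-1},v_{k-1}),\ (u_i,v_j).$$
Each gives an inversion between $\delta$ and $\delta'$, because its condition involves only the words $\mathsf Ru_k$ and $\mathsf Lv_k$. These inversions are distinct by Lemma 6.2. This contradicts (I) and proves the claim.

Since $|\mathcal A_{j+1}|\le1+DM_j|\mathcal A_j|$, the claim gives
$$|\mathcal A_{k+1}|\le\prod_{j=1}^k(1+DM_j)\le(2D)^k(2k+1)^{k-1}3^{2k+1}.$$
There are at most $D$ trees. Lemma 6.1 now gives $|\Gamma|\le(Ck|\chi|)^{k+1}$. $\blacksquare$
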